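\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
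\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[The Singular Set in the Biharmonic Alt-Caffarelli Problem]{The Singular Set in the Biharmonic Alt-Caffarelli Problem Has Codimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of $\int(\Delta u)^2+|\{u>0\}|$ with positive Navier data in every dimension $n$. We prove that the free boundary has finite area and is a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-5$, which is empty for $n\le 4$. The dimension bound holds for all local minimizers with positive Laplacian and is optimal in this class.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{History and Context}
Replacing the Dirichlet integral in the functional of Alt and Caffarelli \cite{AC} by a bending energy leads to
\[
\E(u):=\int_\Omega(\Delta u)^2\dd x+|\{u>0\}|,\qquad \Omega\subset\R^n .
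\]
Minimizers can change sign, and the regularity of the free boundary $\{u=0\}$ depends on the size of the \emph{singular set}
\[
\Sigma:=\{x\in\Omega: u(x)=0,\ \nabla u(x)=0\}.
\]
Dipierro, Karakhanyan and Valdinoci \cite{DKV} introduced the problem and proved that $\Delta u\in BMO_{loc}$. Under a nondegeneracy assumption they showed that the part of $\Sigma$ where the free boundary is not close to a quadratic cone has finite $\Ha^{n-2}$-measure.

For $n=2$ and positive Navier data, M\"uller \cite{M1} proved that $\Sigma=\emptyset$, that $u$ and the free boundary are $C^2$, and that $u$ solves an equation with a surface measure on the right hand side. He later obtained the optimal $C^{2,1}$-regularity \cite{M2} and treated anisotropic operators \cite{M3}, again in the plane. We know of no bound in the literature for the whole singular set when $n\ge3$. The articles \cite{GM1,GM2,LN,DHN} mainly concern the penalization $|\{u\ne0\}|$, whose minimizers behave differently.

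Here we extend the main theorem of \cite{M1} to every dimension, with the bound $\dim\Sigma\le n-5$. The difficulty comes from singular points at which $\Delta u=\infty$. A blow-up at such a point needs a normalization under which the measure term disappears. The limit therefore does not inherit minimality for $\E$, and Federer's dimension reduction does not apply to it. We recover the measure term through a second blow-up.

\subsection{Model and Main Results}
\begin{definition}[Minimizers and Local Minimizers]\label{def:min}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^2$-domain and let $u_0\in C^\infty(\overline\Omega)$ be positive on $\partial\Omega$. A \emph{minimizer} is a function of least energy in
\[
\A(u_0):=\{u\in W^{2,2}(\Omega):u-u_0\in W^{1,2}_0(\Omega)\}.
\]
In an arbitrary domain, $u\in W^{2,2}_{loc}$ is a \emph{local minimizer} if no compactly supported $W^{2,2}$-perturbation lowers the energy, computed on the support of the perturbation.
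\end{definition}

Minimizers exist by \cite[Lemma 2.1]{DKV}. Throughout, $\dim$ denotes Hausdorff dimension.

\begin{theorem}[Regularity and Nodal Set]\label{thm:main}
Let $u\in\A(u_0)$ be a minimizer.
\begin{enumerate}
\item If $n\ge5$ then $\dim\Sigma\le n-5$. If $n\le4$ then $\Sigma=\emptyset$.
\item The set $\{u=0\}$ is compact in $\Omega$ and has finite $\Ha^{n-1}$-measure. The set $\{u=0\}\setminus\Sigma$ is a real analytic hypersurface, $u$ is analytic up to it from either side, and $u\in C^{2,1}_{loc}(\Omega\setminus\Sigma)$.
\item One has $u\in W^{3,p}_{loc}(\Omega)$ for all $p<2$. On compact subsets, $\nabla u$ has the modulus of continuity $Cr\sqrt{\log(1/r)}$.
\item For all $\phi\in C^2(\overline\Omega)$ vanishing on $\partial\Omega$,
\begin{equation}\label{eq:EL}
2\int_\Omega\Delta u\,\Delta\phi\dd x=-\int_{\{u=0\}}\frac{\phi}{|\nabla u|}\dd\Ha^{n-1}.
\end{equation}
\end{enumerate}
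\end{theorem}

The core is the following local statement.

\begin{theorem}[Sharp Dimension Bound]\label{thm:local}
Let $u$ be a local minimizer in a domain of $\R^n$, $n\ge5$, with $\Delta u\ge0$ and $\Delta u\not\equiv0$. Then $\dim\Sigma\le n-5$. For every $n\ge5$ there is such a local minimizer with $\dim\Sigma=n-5$.
\end{theorem}

The example showing equality does not satisfy Navier conditions, so optimality is claimed only for Theorem \ref{thm:local}.

In Section \ref{sec:hess} we attach an approximate Hessian to each ball and compute how it changes with the radius. This follows the idea of Andersson, Shahgholian and Weiss \cite{ASW} for the unstable obstacle problem, and it uses the Hessian of the fundamental solution as in \cite{Fr,CF,M1}. Section \ref{sec:class} shows that blow-ups at points of infinite Laplacian either have rank two or are indefinite of rank at least four.

In the first case (Section \ref{sec:two}) the second blow-up leads to an unstable obstacle problem in $\R^{n-2}$, of the kind studied by Monneau and Weiss \cite{MW}. In the second case (Section \ref{sec:four}) only the signature $(3,1)$ is critical. There we blow up relative to cylindrical solutions, in the spirit of Simon \cite{Si}. At an exponentially small amplitude a nonlinear limit problem appears. It is related to the extension problem for the logarithmic Laplacian \cite{CHW} and has a monotonicity formula of Weiss type \cite{We}. The theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:opt} contains the example.

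\section{Preliminaries}
\subsection{Notation}
We write $u_{x,r}(\xi):=r^{-2}u(x+r\xi)$. This rescaling preserves local minimality. Matrices carry the Hilbert-Schmidt norm, and $s^\pm:=\max\{\pm s,0\}$. Where $\nabla U\neq0$ we set
\[
\delta(U):=|\nabla U|^{-1}\Ha^{n-1}\llcorner_{\{U=0\}},\qquad
\langle\delta'(U),\eta\rangle:=-\int\dv(\eta X)\dd\delta(U).
\]
In the second formula $U\in C^2$, and $X$ is any $C^1$-field with $X\cdot\nabla U=1$ near $\{U=0\}$. These are the first two derivatives of $s\mapsto\chi_{\{U+s>0\}}$ at $s=0$. Sets converge in the sense of Kuratowski, and subsequences are not relabeled.

\begin{lemma}[{Density Points, cf. \cite[2.10.19]{Fe} and \cite[Chapter 11]{G1}}]\label{lem:dens}
Let $S\subset\R^n$ and $s>0$. For $\Ha^s$-almost every $x\in S$ there are $r_k\to0$ such that $r_k^{-1}(S-x)\cap\overline B_1$ converges to a set of positive $\Ha^s$-measure.
\end{lemma}

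We repeatedly use a logarithmic cutoff in four variables. Let $x=(x',x'')\in\R^4\times\R^{n-4}$ and fix $0\not\equiv\eta\in C_0^\infty(B_1^{n-4};[0,1])$. For small $s>0$, truncate and smooth $\log|x'|/\log\sqrt s$ to a radial $\varphi_s\in C^\infty_0(B_1^4;[0,1])$ with $\varphi_s=1$ for $|x'|\le2\sqrt s$. Since $\Delta\log|x'|=2|x'|^{-2}$ and $|S^3|=2\pi^2$, the function $\Phi_s:=s\varphi_s(x')\eta(x'')$ satisfies
\begin{equation}\label{eq:cut}
\int(\Delta\Phi_s)^2=\frac{(16\pi^2+o(1))s^2}{\log(1/s)}\int\eta^2,\qquad |D^2\Phi_s|\le\frac{Cs}{s+|x'|^2}.
\end{equation}

\subsection{Variational Inequality}
\begin{lemma}[The Biharmonic Measure]\label{lem:mu}
Let $u$ be a local minimizer in $\Omega$. Then $\mu:=-2\Delta^2u$ is a nonnegative measure, $\mu(B_r(x))\le Cr^{n-2}$ whenever $B_{2r}(x)\subset\Omega$, and
\begin{equation}\label{eq:var}
\int\phi\dd\mu\le\int(\Delta\phi)^2+\int\big(\chi_{\{u+\phi>0\}}-\chi_{\{u>0\}}\big)\qquad\forall\phi\in C^2_0(\Omega).
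\end{equation}
Moreover, $(x,x_{n+1})\mapsto u(x)$ is a local minimizer in $\Omega\times\R$.
\end{lemma}
\begin{proof}
Local minimality is \eqref{eq:var} with left hand side $-2\int\Delta u\Delta\phi$. The last integral is nonpositive for $\phi\le0$, so scaling $\phi$ gives $\mu\ge0$. Testing with $r^2$ times a cutoff function gives the growth bound. For the last claim, integrate the inequality over the slices and use $\int(\Delta_x\phi)^2\le\int(\Delta\phi)^2$, which follows from Plancherel's theorem.
\end{proof}

\section{Regularity and the Approximate Hessian}\label{sec:hess}
Until Section \ref{sec:proof}, $u$ is as in Theorem \ref{thm:local} and $n\ge5$. After rescaling we assume $B_8\subset\Omega$, replace $\mu$ by its restriction to $B_2$, and replace $\Sigma$ by $\Sigma\cap B_{1/2}$. Constants may depend on $n$ and $u$. In $B_2$ we have
\[
u=h-\tfrac12G*\mu,\qquad G(x):=\frac{|x|^{4-n}}{2(n-2)(n-4)|S^{n-1}|},
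\]
with $h$ biharmonic. With $\theta=x/|x|$ and $c_n:=(4(n-2)|S^{n-1}|)^{-1}$,
\[
-\tfrac12D^2G(x)=c_n|x|^{2-n}\big(I-(n-2)\theta\otimes\theta\big).
\]
Fix a smooth $\zeta$ with $\zeta=0$ on $[0,\frac12]$, $\zeta=1$ on $[1,\infty)$ and $\zeta'>0$ in between. For $x\in B_{3/2}$ and $r>0$ define
\begin{gather*}
A(x,r):=D^2h(x)-\frac12\int\zeta\Big(\frac{|x-y|}r\Big)D^2G(x-y)\dd\mu(y),\\
\tau:=\tr A,\qquad \hat\tau:=\max\{\tau,1\},\qquad Q:=\tau^2-2|A|^2,\\
m(x,r):=\sup_{B_s(y)\subset B_r(x)}\frac{\mu(B_s(y))}{s^{n-2}},\qquad
\kappa(x,r):=\min\{r,1\}+\sum_{j\ge0}2^{-j}m(x,2^jr).
\end{gather*}
Then $\kappa\le C$ and $|A|\le C\hat\tau$. As $r\downarrow0$, $\tau(x,r)$ increases to the value at $x$ of the superharmonic function $\Delta u$. This value lies in $(0,\infty]$ by the strong maximum principle.

\begin{lemma}[Quadratic Approximation]\label{lem:quad}
Let $\Lambda\ge1$, let $r$ be small and let $y,y'\in B_{\Lambda r}(x)$, $s:=|y-y'|$. Then
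\[
|\nabla u(y)-\nabla u(y')-A(x,r)(y-y')|\le C_\Lambda\kappa(x,r)\,s\log(4\Lambda r/s),
\]
and $|A(y,r')-A(x,r)|\le C_\Lambda\kappa(x,r)$ for $r/\Lambda\le r'\le\Lambda r$. Moreover, $u\in C^{1,\alpha}_{loc}\cap W^{3,p}_{loc}$ for all $\alpha<1$ and $p<2$.
\end{lemma}
\begin{proof}
Summing over dyadic annuli gives
\begin{gather*}
\int_{B_{3s}(y)}|y-\cdot|^{3-n}\dd\mu\le C\kappa s,\qquad
\int_{B_{8\Lambda r}(x)\setminus B_{2s}(y)}|y-\cdot|^{2-n}\dd\mu\le C\kappa\log\frac{4\Lambda r}s,\\
r\int_{\R^n\setminus B_{r/2}(x)}|x-\cdot|^{1-n}\dd\mu\le C\kappa .
\end{gather*}
The two estimates follow by using $\nabla G$ in $B_{2s}(y)$, $D^2G$ in the rest of $B_{8\Lambda r}(x)$, and $D^3G$ outside. Next, $|D^3G*\mu|$ is locally bounded by $C+C\sum_{j\ge0}f_j$, where $f_j(x):=2^{j(n-1)}\mu(B_{2^{-j}}(x))$. Since $\|f_j\|_\infty\le C2^j$ and $\|f_j\|_1\le C2^{-j}$, the series converges in $L^p$ for $p<2$.
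\end{proof}

\begin{lemma}[The Regular Part]\label{lem:reg}
Away from the singular set one has $\mu=\delta(u)$, the set $\{u=0\}$ is analytic, and $u$ is $C^{2,1}$ and analytic up to $\{u=0\}$ from either side.
\end{lemma}
\begin{proof}
The formula for $\mu$ follows by inserting $s\phi$ in \eqref{eq:var} and differentiating at $s=0$. Thus $v:=\Delta u$ is locally a harmonic function plus a single layer potential with $C^{0,\alpha}$-density on a $C^{1,\alpha}$-surface. Such a potential is continuous and $C^{1,\alpha}$ up to either side \cite{Mi}. Hence $u\in C^{2,\alpha}$. Surface and density gain one derivative, so $v$ is $C^{2,\alpha}$ up to either side.

Assume $\partial_nu>0$ and use the hodograph variables $y=(x_1,\dots,x_{n-1},u)$, as in \cite{KNS}. Put $\xi(y):=x_n$, $V(y):=v(x)$ and $a^{ij}(\nabla\xi):=\nabla y_i\cdot\nabla y_j$. For $y_n\ne0$,
\[
a^{ij}\xi_{ij}+V\xi_n=0,\qquad a^{ij}V_{ij}+VV_n=0 .
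\]
The jumps across $y_n=0$ are $[\xi]=[\xi_n]=[V]=0$ and $[V_n]=-1/(2a^{nn})$. After reflection this is an analytic elliptic system in a half ball. Its linearization is triangular, with two copies of the transmission problem for $a^{ij}\partial_{ij}$ on the diagonal, so the complementing condition holds. Solutions of such systems that are $C^{2,\alpha}$ up to the flat boundary are analytic up to it \cite[Section 6.8]{Mo}. Together with $u\in C^2$ this gives $u\in C^{2,1}$.
\end{proof}

We now put $r=e^{-t}$ and denote $\partial_t$ by a dot. Let $\mu_{x,r}(E):=r^{2-n}\mu(x+rE)$ and $\nu_t:=c_n|\xi|^{3-n}\zeta'(|\xi|)\mu_{x,r}$, and write $|\nu_t|$ for the total mass. With $\theta=\xi/|\xi|$, differentiation gives
\begin{equation}\label{eq:flow}
\dot A=\int\big(I-(n-2)\theta\otimes\theta\big)\dd\nu_t,\quad\dot\tau=2|\nu_t|,\quad
\dot Q=4(n-2)\int\theta^TA\theta\dd\nu_t .
\end{equation}
Suppose $u(x)=0$. Since $u=0$ on $\supp\mu$, Lemma \ref{lem:quad} gives $|\theta^TA\theta|\le C(\kappa+|\nabla u(x)|/r)$ on $\supp\nu_t$. Integrating in $t$,
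\begin{equation}\label{eq:Q}
|Q(x,r)|\le C\big(\hat\tau(x,r)+|\nabla u(x)|/r\big).
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A$. If $|Q|\le C\tau$ and $\tau$ is large, then $\lambda_1\le|A|\le\frac45\tau$, and therefore
\begin{equation}\label{eq:two}
\lambda_2\ge\tau/(5n).
\end{equation}

\begin{lemma}[Improved Mass Bound]\label{lem:mass}
For $x\in B_1$ one has $\kappa(x,r)\le C/\hat\tau(x,r)$.
\end{lemma}
\begin{proof}
We first show that at $(x,r)$
\begin{equation}\label{eq:mass}
\hat\tau m\le C+C\sqrt{\hat\tau\kappa}.
\end{equation}
We may assume that $\tau=\tau(x,r)$ is large. It suffices to estimate $\mu(B_s(y))$ for $y\in B_r(x)$ with $u(y)=0$ and $s\le2r$. Then $\tau(y,s)\ge\tau-C$, and $|u_{y,s}-P|\le C\kappa$ in $B_2$, where
\[
P(\xi):=s^{-1}\nabla u(y)\cdot\xi+\tfrac12\xi^TA(y,s)\xi .
\]
We claim that $|\{|P|\le b\}\cap B_2|\le Cb/\tau$ for all $b>0$. If $|\nabla u(y)|\ge4s|A(y,s)|$, a directional derivative of $P$ is at least $c\tau$ in $B_2$, and the claim follows. Otherwise \eqref{eq:Q} and \eqref{eq:two} apply at $(y,s)$. On each plane parallel to the first two eigenvectors, $\{|P|\le b\}$ then has area at most $4\pi b/\sqrt{\lambda_1\lambda_2}$, and the claim follows again.

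Test \eqref{eq:var} for $u_{y,s}$ with $b$ times a cutoff function. This gives $b\,\mu_{y,s}(B_1)\le Cb^2+C(b+\kappa)/\tau$. The choice $b=\sqrt{\kappa/\tau}$ proves \eqref{eq:mass}.

Let $S:=\sup_{r'\ge r}\hat\tau(x,r')m(x,r')<\infty$. Since $\hat\tau(x,r')\le C(1+j)\hat\tau(x,2^jr')$, we have $\hat\tau\kappa\le C+CS$ at all radii $r'\ge r$. Hence $S\le C+C\sqrt S$, and $S\le C$.
\end{proof}

By \eqref{eq:flow} and Lemma \ref{lem:mass},
\begin{equation}\label{eq:slow}
|\dot A|\le C\dot\tau\le C/\hat\tau,\qquad |A(x,r)|\le C\sqrt{\log(1/r)}\quad(r\le\tfrac12).
\end{equation}
Now let $x\in\Sigma$, let $r$ be small and $\tau\ge1$. For $\xi,\xi'\in B_\Lambda$ and $s\le\Lambda$ we obtain
\begin{equation}\label{eq:app}
\begin{gathered}
|\nabla u_{x,r}(\xi)-\nabla u_{x,r}(\xi')-A(\xi-\xi')|\le\frac{C_\Lambda}\tau|\xi-\xi'|\log\frac{4\Lambda}{|\xi-\xi'|},\\
\|u_{x,r}-\tfrac12\xi^TA\xi\|_{C^1(B_\Lambda)}\le\frac{C_\Lambda}\tau,\qquad \mu_{x,r}(B_s(\xi))\le\frac{C_\Lambda}\tau s^{n-2}.
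\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{eq:Qlog}
|\theta^TA\theta|\le C/\tau\ \text{ on }\supp\nu_t,\qquad|\dot Q|\le C\dot\tau/\tau,\qquad|Q|\le C(1+\log\tau).
\end{equation}

\section{Classification of Singular Points}\label{sec:class}

\begin{lemma}[Points of Finite Laplacian]\label{lem:fin}
The set $\{x\in\Sigma:\Delta u(x)<\infty\}$ has dimension at most $n-5$.
\end{lemma}
\begin{proof}
At such a point $A(x,r)$ is bounded. Also $\int|x-y|^{2-n}\dd\mu(y)<\infty$, so $\mu_{x,r}\to0$ locally. By Lemma \ref{lem:quad}, every sequence $u_{x,r_k}$ with $r_k\to0$ subconverges in $C^1_{loc}$ to a biharmonic function $p$ with $|p|\le C|\xi|^2$. Thus $p$ is a quadratic form, and $\Delta p=\Delta u(x)>0$. Testing \eqref{eq:var} with $-\phi$ and using Fatou's lemma,
\[
|\{0<p<\phi\}|\le\int(\Delta\phi)^2\qquad\text{for all }0\le\phi\in C_0^\infty(\R^n).
\]
If $p$ were indefinite, the left side would be at least $cs$ for $\phi$ equal to $s$ times a cutoff function, while the right side is $O(s^2)$. So $p\ge0$. If $p$ depended on only four variables $x'$, the left side would be at least $cs^2$ for $\phi=\Phi_s$, contradicting \eqref{eq:cut}. Hence $p$ has rank at least five. Limits of $r_k^{-1}(\Sigma-x)$ lie in $\{\nabla p=0\}$, and Lemma \ref{lem:dens} gives the claim.
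\end{proof}

Now let $x\in\Sigma$ with $\tau\to\infty$. Let $N$ be the span of the eigenvectors for $\lambda_3,\dots,\lambda_n$, let $A_N$ be $A$ composed with the projection onto $N$, and set $\ell:=|A_N|$. Expanding $Q$ gives
\begin{equation}\label{eq:trace}
(2\tau-\tr A_N)\tr A_N=Q+(\lambda_1-\lambda_2)^2+2\ell^2 .
\end{equation}

\begin{lemma}[Dichotomy]\label{lem:dich}
There are $c_0,C_0>0$ such that either $\ell\ge c_0\tau$ for all large $t$, or $\ell\le C_0(1+Q^-)/\tau$ for all large $t$.
\end{lemma}
We call $x$ \emph{indefinite} in the first case and \emph{of rank two} in the second.
\begin{proof}
Suppose that $t$ is large and $C_0(1+Q^-)/\tau\le\ell\le c_0\tau$. For small $c_0$, \eqref{eq:two} separates $\lambda_2$ from $\lambda_3$. So $\ell$ is differentiable and
\begin{equation}\label{eq:ell}
\ell\dot\ell=\int\big(\tr A_N-(n-2)\theta^TA_N\theta\big)\dd\nu_t .
\end{equation}
By \eqref{eq:trace}, $\tr A_N\ge-\ell/C_0$. By \eqref{eq:Qlog}, $\theta^TA_N\theta\le\theta^TA\theta\le C\ell/C_0$ on $\supp\nu_t$. We claim that for large $C_0$
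\begin{equation}\label{eq:esc}
\dot\ell\ge c_1\dot\tau,\qquad\text{with $c_1>0$ independent of }c_0 .
\end{equation}
This is clear if $\tr A_N\ge\ell/2$. Otherwise $\lambda_n\le-\ell/(4n)$. Then $z^TA_Nz\le-c\ell$ for $z$ in a ball of fixed radius contained in $N\cap\{\frac58<|z|<\frac78\}$. For such $z$, \eqref{eq:app} shows that the zeros of $y\mapsto u_{x,r}(y+z)$ in the unit disc of $N^\perp$ surround the origin and satisfy $|y|\approx\sqrt{\ell/\tau}$ and $|\nabla_yu_{x,r}|\approx\sqrt{\ell\tau}$. The integral of $|\nabla_yu_{x,r}|^{-1}$ over these zeros is therefore at least $c/\tau$. By Lemma \ref{lem:reg} and Fubini's theorem,
\[
\nu_t(\{\theta^TA_N\theta\le-c\ell\})\ge c/\tau\ge c|\nu_t|.
\]
Inserting this in \eqref{eq:ell} proves \eqref{eq:esc}.

Choose $c_0<c_1$. By \eqref{eq:Qlog}, the derivative of $(1+Q^-)/\tau$ is $o(\dot\tau)$. Hence, once $\ell$ exceeds $C_0(1+Q^-)/\tau$ at a large time, it does so forever. From then on $\ell-c_0\tau$ grows at rate at least $(c_1-c_0)\dot\tau$ whenever it is nonpositive. As $\tau\to\infty$, the first alternative follows.
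\end{proof}

\begin{lemma}[Blow-ups at Indefinite Points]\label{lem:indef}
At an indefinite point, every limit of $A/\tau$ as $t\to\infty$ has a negative eigenvalue and at least three positive ones.
\end{lemma}
\begin{proof}
By \eqref{eq:slow}, $A$ is a Lipschitz function of $\tau$. Given $\tau_k\to\infty$, the functions $Y_k(s):=A|_{\tau=s\tau_k}/\tau_k$ subconverge locally uniformly on $(0,\infty)$ to some $Y$. It satisfies $\tr Y=s$ and $2|Y|^2=s^2$, and it has rank at least three. Almost everywhere $2Y_k'=I-(n-2)\Theta_k$, where $\Theta_k$ is the $\nu_t$-average of $\theta\otimes\theta$.

Suppose that $Y(s)$ is indefinite and put $p:=\frac12\xi^TY(s)\xi$. By \eqref{eq:app} and Lemma \ref{lem:reg}, $\tau_k\mu_{x,r}\to\delta(p)$ away from $\ker Y(s)$. The growth bound in \eqref{eq:app} excludes concentration on this kernel, whose dimension is at most $n-3$. So near $s$ we have $2Y'=I-(n-2)\Theta$, where $\Theta$ is the average of $\theta\otimes\theta$ with respect to $\delta(p)\llcorner_{B_1}$. The same growth bound holds for $\delta(p)$ and allows us to differentiate $|\{p<0\}\cap B_1|$ in $s$. The derivative is a positive multiple of
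\[
-(n-2)\,Y':\Theta=2|Y'|^2-1 .
\]
This is nonnegative, because $|Y'|\ge|Y|'=1/\sqrt2$. Hence $Y$ stays indefinite for all larger $s$.

Assume now that $Y(1)\ge0$. Then $Y\ge0$ on $(0,1]$. Let $\Pi$ be the projection onto $\ker Y(\frac12)$. For $s$ near $\frac12$ and large $k$, \eqref{eq:Qlog} forces $(n-2)|\Pi\theta|^2\ge n-\frac52$ on $\supp\nu_t$. Hence
\[
2\tr(\Pi Y_k)'\le(n-3)-(n-\tfrac52)=-\tfrac12 .
\]
So $\tr(\Pi Y(s))<0$ for $s$ slightly larger than $\frac12$, a contradiction. Thus $Y(1)$ is indefinite. If it had at most two positive eigenvalues, we would get $\tr Y(1)<\sqrt2|Y(1)|$, which is false.
\end{proof}

\section{Points of Rank Two}\label{sec:two}
Let $x$ be of rank two and put $d:=n-2$. We write $\tO(b)$ for a quantity bounded by $Cb(\log\tau)^C$. Here constants may also depend on $x$ and on a fixed radius $\Lambda$.

By \eqref{eq:Qlog}, $\ell=\tO(\tau^{-1})$, and on $\supp\nu_t$ the component of $\theta$ in $N^\perp$ is $\tO(\tau^{-1})$. So \eqref{eq:flow} gives $|\partial_t(\lambda_1-\lambda_2)|\le\tO(\tau^{-2})\dot\tau$, and $\lambda_1-\lambda_2$ is bounded. Setting $M:=2\tau A_N$ and using \eqref{eq:trace},
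\begin{equation}\label{eq:M}
|M|=\tO(1),\qquad\tr M=Q+O(1),\qquad4\lambda_1\lambda_2=\tau^2\big(1+\tO(\tau^{-2})\big).
\end{equation}

\subsection{Reduction to a Second Order Problem}
Fix a large $t$ and write $\xi=(y,z)\in N^\perp\times N=\R^2\times\R^d$. Let $D_R$ denote the ball of radius $R$ in $\R^d$. Define
\[
v:=2\tau u_{x,r},\qquad g(z):=\min_{|y|\le\tau^3}v(y,z),\qquad\tilde\mu:=\frac\tau{4\pi}\mu_{x,r}\llcorner_{\{|y|\le\tau^3\}},
\]
and let $\varrho$ be the image of $\tilde\mu$ under $(y,z)\mapsto z$. Further, set
\begin{gather*}
\widetilde K(\xi,\xi'):=G(\xi-\xi')-G(\xi')+\xi\cdot\nabla G(\xi')-\tfrac12\zeta(|\xi'|)\,\xi^TD^2G(\xi')\xi,\\
K(z,z'):=-4\pi\widetilde K((0,z),(0,z')).
\end{gather*}
Since $(n-2)|S^{n-1}|=2\pi|S^{n-3}|$, the function $4\pi G(0,\cdot)$ is the fundamental solution of $-\Delta$ in $\R^d$. Hence $\Delta_zK(\cdot,z')$ is the Dirac measure at $z'$.

An \emph{error of size $b$} is a function on $D_\Lambda$ whose modulus is at most $\tO(b)+\int|z-z'|^{2-d}\dd\alpha(z')$ for a measure $\alpha$ of mass $\tO(b)$.

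\begin{lemma}[Reduction]\label{lem:red}
Let $\tau^{-3}\le R\le\tau^3$.
\begin{enumerate}
\item[(a)] Over $D_R$, the support of $\tilde\mu$ lies in $\{|y|\le\tO(R/\tau)\}$. In $D_\Lambda$ one has $|g-\frac12z^TMz|\le C$ and $|\nabla g|\le C(1+|M|)$. Moreover, $v(y,z)=g(z)+\tO(\tau^{-2})$ if $z\in D_\Lambda$ and $|y|=\tO(\tau^{-2})$.
\item[(b)] For $s\le1$ one has $|\{|g|\le s\}\cap D_\Lambda|\le Cs+\tO(\tau^{-2})$. Also
\[
\big|\varrho-\chi_{\{g<0\}}\dd z\big|(D_R)=\tO(\tau^{-2})R^d .
\]
\item[(c)] Let $\Phi\in C^2_0(B_\Lambda)$ be even in $y$ with $|\Phi|\le\Lambda$, and let $\phi:=\Phi(0,\cdot)$. Then
\[
\int\big[(g+\phi)^--g^-+\phi\chi_{\{g<0\}}\big]\dd z\le\frac1{8\pi}\int(\Delta\Phi)^2+\tO(\tau^{-2})[\Phi],
\]
where $[\Phi]:=\|\Phi\|_\infty+\int\sup_y|D_y^2\Phi|\dd z+\tau^{-8}$.
\item[(d)] Up to an error of size $\tau^{-2}$,
\[
g(z)=\tfrac12z^TMz+\int_{\{g<0\}\cap D_{\tau^3}}K(z,z')\dd z'.
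\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:slow}, $u_{x,Rr}$ satisfies \eqref{eq:app} with the same matrix $A=A(x,r)$ and with $\tO(1)$ in place of $C_\Lambda$. Therefore $v\ge c\tau^2|y|^2-\tO(R^2)$ over $D_R$, and it suffices to prove (b) for $R=\Lambda$. By \eqref{eq:app}, a minimum point $y(z)$ of $v(\cdot,z)$ satisfies $|y(z)|\le C\tau^{-2}$ for $z\in D_\Lambda$, and (a) follows.

In the slice over $z$ we use elliptic polar coordinates $(\varsigma,\vartheta)$ with
\[
\varsigma=\tau\,(y-y(z))^TA\,(y-y(z)).
\]
By \eqref{eq:M}, $\mathrm dy=(1+\tO(\tau^{-2}))\tau^{-2}\dd\varsigma\dd\vartheta$. Since $\nabla_yv(y(z),z)=0$, \eqref{eq:app} gives $\partial_\varsigma v=1+\tO(\tau^{-2})$ for $\varsigma\ge\tau^{-10}$ and $|y|\le1$, while $v=g+O(\tau^{-10})$ for smaller $\varsigma$. Hence for bounded $s'<s$
\[
\frac{\tau^2}{2\pi}|\{y:s'<v\le s\}|=(s-g)^+-(s'-g)^++\tO\big(\tau^{-2}(s-s')+\tau^{-10}\big).
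\]
For the same reason, $\varrho$ has density $1+\tO(\tau^{-2})$ on $\{g<-\tau^{-2}\}$. It vanishes on $\{g>0\}$.

Test \eqref{eq:var} with $\Phi/(2\tau)$ and multiply by $\tau^2/(2\pi)$. Only points with $|y|=\tO(\tau^{-1})$ contribute to the measure term, and there $|\Phi-\phi|\le\tO(\tau^{-2})\sup_y|D^2_y\Phi|$. We get
\begin{equation}\label{eq:pre}
\int\Phi\dd\tilde\mu+\int\big[(g+\phi)^--g^-\big]\dd z\le\frac1{8\pi}\int(\Delta\Phi)^2+\tO(\tau^{-2})[\Phi].
\end{equation}
Add these inequalities for $\Phi$ and $-\Phi$, using
\begin{equation}\label{eq:second}
(g+\phi)^-+(g-\phi)^--2g^-=(|\phi|-|g|)^+ .
\end{equation}
With $\Phi$ equal to $2s$ times a cutoff function and $s\ge\tau^{-2}$, this gives the first part of (b).

Over $\{|g|\le\tau^{-2}\}$ the support of $\tilde\mu$ lies in $\{|y|\le C\tau^{-2}\}$. Cover $\{|g|\le\tau^{-2}\}$ by grid cubes of side $\tau^{-2}$. By \eqref{eq:app}, the $\varrho$-measure of each cube is at most $C$ times its volume. By (a), the cubes lie in $\{|g|\le\tO(\tau^{-2})\}$. So $\varrho(\{|g|\le\tau^{-2}\}\cap D_\Lambda)=\tO(\tau^{-2})$. This completes (b), and (c) follows from \eqref{eq:pre}.

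For (d), note that $u(x)=0$ and $\nabla u(x)=0$ give
\[
v(0,z)=\tfrac12z^TMz-\tau\int\widetilde K((0,z),\xi')\dd\mu_{x,r}(\xi')+O(\tau r).
\]
The last term is negligible by \eqref{eq:slow}. The regions $|\xi'|\le2\tau^{-3}$ and $|\xi'|\ge\tau^3/2$ contribute $O(\tau^{-2})$. Split the rest into dyadic pieces $|z'|\approx R$, where $\xi'=(y',z')$. On such a piece
\[
|\widetilde K|\le C|z-z'|^{2-d}\chi_{\{R\le4\Lambda\}}+CR^{-d}\min\{R,R^{-1}\}.
\]
By the proof of (b) at scale $R$, the part over $\{|g|\le\tau^{-2}R^2\}$ is an error of size $\tau^{-2}$, and elsewhere $\varrho$ has density $\chi_{\{g<0\}}+\tO(\tau^{-2})$. On the latter part we replace $y'$ by $0$. This costs $\tO(\tau^{-2})$, because the kernel is even in $y'$ and $|y'|\le b=\tO(R/\tau)$. For the singular term $G(\xi-\xi')$ one uses
\[
\int_{|z'|\le C}\big[|z'|^{2-d}-(|z'|^2+b^2)^{1-d/2}\big]\dd z'\le Cb^2\log(1/b).\qedhere
\]
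\end{proof}

\subsection{Points with Bounded Second Blow-up}
\begin{lemma}[Dimension Bound - I]\label{lem:bdd}
The points of rank two at which $Q$ is bounded below form a set of dimension at most $n-5$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:dich} it suffices to treat, for each $j$, the set $S_j$ of rank two points with $|M|\le j$ for all $t\ge j$. Suppose $\Ha^s(S_j)>0$ for some $s>d-3$. Choose $x$, $r_k$ and a limit set $S$ by Lemma \ref{lem:dens}. By Lemma \ref{lem:red} and \eqref{eq:second}, the corresponding functions $g_k$ subconverge locally uniformly to some $g$ with
\begin{equation}\label{eq:unst}
\Delta g=\chi_{\{g<0\}}+c\ \text{ in }\R^d,\qquad\int(|\Phi(0,\cdot)|-|g|)^+\dd z\le\frac1{4\pi}\int(\Delta\Phi)^2 ,
\end{equation}
where $c$ is a constant and $\Phi\in C_0^2(\R^n)$ is any function that is even in $y$.

Let $x_k\in S_j$ and $\xi_k:=(x_k-x)/r_k\in\overline B_1$. Since $|A\xi_k|\le C/\tau$, the point $\xi_k$ is within $C\tau^{-2}$ of $N$. For fixed $R>0$ we have $A(x_k,Rr_k)=A+O(\tau^{-1})$, so the corresponding subspaces $N$ differ by an angle $O(\tau^{-2})$. Now \eqref{eq:app} at $(x_k,Rr_k)$ and Lemma \ref{lem:red}(a) show that $S$ lies in
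\[
S(g):=\{z_0\in\R^d:|g(z)|\le C_j|z-z_0|^2\text{ for all }z\}.
\]

Blow-ups of $g$ at points of $S(g)$ exist. They satisfy the inequality in \eqref{eq:unst}, so their zero sets are null sets, and they satisfy the equation too. They are $2$-homogeneous, because the Weiss energy \cite{We,MW}
\[
R^{-d-2}\int_{D_R}\big(|\nabla g|^2-2g^-+2cg\big)-2R^{-d-3}\int_{\partial D_R}g^2
\]
is bounded and has derivative $2R^{-d-4}\int_{\partial D_R}(z\cdot\nabla g-2g)^2$. A blow-up of a homogeneous function at $z_0\ne0$ is invariant in the direction $z_0$. As $s>d-3$, repeated use of Lemma \ref{lem:dens} therefore produces a solution of \eqref{eq:unst} with $|g|\le C(z_1^2+z_2^2)$. Insert $\Phi_s$ with $x'=(y,z_1,z_2)$ and let its parameter tend to zero. The left side is at least a fixed multiple of the square of the parameter, which contradicts \eqref{eq:cut}.
\end{proof}

\subsection{Points with Logarithmic Drift}
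In the remaining case the exact constants matter. The reduction is accurate to order $\tau^{-2}$, and we will see that minimality detects a fifth direction at order $\tau^{-1}$.

\begin{lemma}[Good Scales]\label{lem:good}
Let $x$ be of rank two with $Q$ unbounded below, and put $q(z):=\frac12z^TMz+\frac1{2d}|z|^2$. For a set of integers $t$ of density one,
\begin{equation}\label{eq:good}
\begin{gathered}
\|g-q\|_{L^1(D_3)}\le\tau^{-7/5},\\
D^2q\text{ has at least three eigenvalues of modulus at least }\tau^{-6/5}.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: $g$ is mostly negative.} Let $\omega(z):=4\pi c_n|z|^{3-n}\zeta'(|z|)$, so that $\int_{\R^d}\omega=\frac12$. Put $\beta(t):=\big|\frac12-\tau|\nu_t|\big|$. By Lemma \ref{lem:red}(a),(b),
\begin{equation}\label{eq:beta}
\beta(t-\log R)=R^{-d}\int_{\{g\ge0\}}\omega(z/R)\dd z+\tO(\tau^{-2})\qquad(\tau^{-3}\le R\le\tau^3).
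\end{equation}
The function $d\,z^TMz/|z|^2-\tr M$ has mean zero on spheres. So \eqref{eq:ell} gives in the same way
\[
\partial_t|M|^2=4\int_{\{g\ge0\}}\Big(d\,\frac{z^TMz}{|z|^2}-\tr M\Big)\omega\dd z+\tO(\tau^{-2}).
\]
On $\{g\ge0\}\cap D_1$ we have $z^TMz\ge-C$. By \eqref{eq:M} there is $C_1$ such that
\[
\partial_t|M|^2\ge\beta-\tO(\tau^{-2})\qquad\text{whenever }Q\le-C_1.
\]
On $J:=[t_0,t_0+\tau(t_0)^2]$, the function $\tau$ changes by a bounded factor and $Q$ by a bounded amount. Choose $t_0$ large and with $Q(t_0)$ so negative that $Q\le-C_1$ on $J$. Then $\int_J\beta=\tO(1)$. Since $\partial_t\tau^2=4\tau|\nu_t|$, the function $\tau^2$ grows by the factor $3+o(1)$ on $J$.

Call $t$ \emph{good} if $\int_{|t'-t|\le4\log\tau}\beta(t')\dd t'\le\tau^{-3/2}$. By Chebyshev's inequality, all but a fraction $\tO(\tau^{-1/2})$ of the points of $J$, and of the integers in $J$, are good. At a good time, \eqref{eq:beta} shows that the integral of $|z|^{-d}$ over $\{g\ge0,\ \tau^{-3}\le|z|\le\tau^3/2\}$ is $\tO(\tau^{-3/2})$. Moreover $\int_{\R^d}K(z,z')\dd z'=|z|^2/(2d)$, because this function is radial, vanishes at $0$ and has Laplacian one. Hence Lemma \ref{lem:red}(d) gives
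\begin{equation}\label{eq:gq}
|\{g\ge0\}\cap D_\Lambda|=\tO(\tau^{-3/2}),\qquad g-q\text{ is an error of size }\tau^{-3/2}.
\end{equation}
This proves the first line of \eqref{eq:good}. As $g$ and $q$ have Lipschitz constants $\tO(1)$, it also yields $|g-q|=o(1)$ and $q\le o(1)$ uniformly in $D_3$.

\emph{Step 2: the size of $Q$.} Let $t$ be good and $\xi=(y,z)\in\supp\nu_t$. Then $v(\xi)=0$ and $|y|=o(1)$. The function $v-\tau\xi^TA\xi$ has bounded gradient, so
\[
-\tau\,\xi^TA\xi=g(z)-\tfrac12z^TMz+o(1)=\frac{|\xi|^2}{2d}+o(1).
\]
By \eqref{eq:flow}, $\dot Q=-(1+o(1))\dot\tau/\tau$ at good times. At all times, $|\dot Q|+\dot\tau/\tau\le C\tau^{-2}$. Thus $Q+\log\tau$ changes by $o(1)$ over $J$. In particular $Q$ is smaller at the right endpoint of $J$, and we may repeat the argument from there. It follows that good integers have density one and that
\[
\Delta q=Q+O(1)=-(1+o(1))\log\tau .
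\]

\emph{Step 3: three eigenvalues.} Suppose that the second line of \eqref{eq:good} fails at a large good time. By Step 2 and $q\le o(1)$, after a rotation we have in $D_3$
\[
q\ge q_0-C\tau^{-6/5},\qquad q_0:=-\tfrac12(b_1z_1^2+b_2z_2^2),
\]
with $b_1,b_2\ge1$ and $b_1+b_2=(1+o(1))\log\tau$. Apply Lemma \ref{lem:red}(c) to $\Phi_s$ with $x'=(y,z_1,z_2)$ and $s:=\tau^{-11/10}$. By \eqref{eq:cut}, $[\Phi_s]=\tO(s)$, and the right side equals
\[
\Big(\frac{10}{11}+o(1)\Big)\frac{2\pi s^2}{\log\tau}\int\eta^2 .
\]
The left side is $\int_{\{g<0\}}(g+\phi)^+$. Restrict it to $Z:=\{z_1^2+z_2^2\le2s\}\cap D_2$, where $\phi=s\eta$. We have $|Z|\le Cs$ and $\int_Z|z-z'|^{2-d}\dd z\le Cs\log(1/s)$ for all $z'$. By \eqref{eq:gq}, the left side is therefore at least
\begin{align*}
\int(q_0+s\eta)^+\dd z-Cs\tau^{-6/5}&=\frac{\pi s^2}{\sqrt{b_1b_2}}\int\eta^2-Cs^2\tau^{-1/10}\\
&\ge(1-o(1))\frac{2\pi s^2}{\log\tau}\int\eta^2 .
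\end{align*}
This is a contradiction.
\end{proof}

\begin{lemma}[Dimension Bound - II]\label{lem:unb}
The points of rank two at which $Q$ is unbounded below form a set of dimension at most $n-5$.
\end{lemma}
\begin{proof}
Let $x,\tilde x$ be two such points with $|x-\tilde x|\le r=e^{-t}$, and suppose that \eqref{eq:good} holds at time $t$ for both. Write $(\tilde x-x)/r=(\tilde y,\tilde z)$. As in the proof of Lemma \ref{lem:bdd}, $|\tilde y|$ and the angle between the two subspaces $N$ are $O(\tau^{-2})$. The ratio of the two values of $\tau$ is $1+O(\tau^{-2})$. By Lemma \ref{lem:red}(a), $g$ is within $C\tau^{-7/5}$ in $L^1(D_1)$ both of $q$ and of a quadratic polynomial with a critical point at $\tilde z$. Hence $|\nabla q(\tilde z)|\le C\tau^{-7/5}$. By \eqref{eq:good}, $\tilde x$ lies within $C\tau^{-1/5}r$ of an $(n-5)$-plane that depends only on $x$ and $t$.

We conclude by counting scales as in \cite{CN}. Fix $i\in\mathbb N$ and put $\theta:=e^{-i}$. Call $j$ bad for $x$ if \eqref{eq:good} fails at $t=ij$ or if $j\le j_0$. After a countable decomposition of our set, we may assume that the constants above are uniform, that $C\tau^{-1/5}\le\theta$ for $j>j_0$, and that each point has at most $J/i$ bad indices $j\le J$ whenever $J\ge J_0$. Group the points by their bad indices up to $J$. There are at most $2^J$ groups.

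The part of one group in a ball of radius $\theta^j$ centered in the group is covered by $C\theta^{5-n}$ such balls of radius $\theta^{j+1}$ if $j$ is not bad, and by $C\theta^{-n}$ otherwise. Here $C=C(n)$. So $C^J\theta^{-(n-5)J-nJ/i}$ balls of radius $\theta^J$ cover the whole set. Its dimension is at most $n-5+C/i$, and $i$ is arbitrary.
\end{proof}

\section{Indefinite Points}\label{sec:four}
\begin{prop}[Dimension Bound - III]\label{prop:four}
Let $x_0$ be indefinite, let $r_k\to0$ and put $S_k:=r_k^{-1}(\Sigma-x_0)\cap\overline B_1$. Then every limit of $S_k$ has dimension at most $n-5$.
\end{prop}

The proof occupies this section. Let $A_k:=A(x_0,r_k)$ and $\tau_k:=\tr A_k$. By \eqref{eq:app}, $|A_ky|\le C/\tau_k$ on $S_k$. The claim is thus immediate if $A_k$ has five eigenvalues of modulus at least one along a subsequence. Otherwise, by Lemma \ref{lem:indef}, we may assume after rotations that $A_k/\tau_k=D^2p_k+O(\tau_k^{-1})$. Here $p_k\to p_\infty$ are quadratic forms of signature $(3,1)$ in $x'$, and from now on
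\[
x=(x',z)\in\R^4\times\R^d,\qquad d:=n-4,\qquad\rho:=|x'|.
\]
The function $u_k:=u_{x_0,r_k}/\tau_k$ locally minimizes $\int(\Delta u)^2+\epsilon|\{u>0\}|$ with $\epsilon:=\tau_k^{-2}$.

\subsection{Reference Solutions}
For a form $p$ of signature $(3,1)$ on $\R^4$, let $H(s):=\Ha^3(S^3\cap\{p+s>0\})$ and $c(p):=-\frac12H''(0)$. For radial $\eta$ with compact support in $\R^4\setminus\{0\}$,
\begin{equation}\label{eq:cp}
\langle\delta'(p),\eta\rangle=-2c(p)\int\eta\,\frac{\mathrm d\rho}\rho .
\end{equation}
We claim that $c(p)>0$. Let $x_+$ be the projection of $x'$ onto the three-dimensional positive eigenspace, and take $X=x_+/(2p(x_+))$. Then $\dv X=1/(2p(x_+))>0$. By homogeneity, $\int X\cdot\nabla\eta\dd\delta(p)$ is a multiple of $\int\eta'\dd\rho=0$. This proves the claim. We set
\[
c_*:=c(p_k),\qquad\gamma^2:=\frac{\epsilon c_*}{8\pi^2},\qquad T:=\frac\pi{2\gamma},\qquad\rho_0:=e^{1-T},\qquad\sigma:=\gamma\rho_0^2 ,
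\]
omitting the index $k$. The number $\sigma$ will be the amplitude at which the problem becomes nonlinear. Since $T\approx\tau_k$, \eqref{eq:slow} and \eqref{eq:app} give $e^{20T}r_k\to0$ and
\begin{equation}\label{eq:close}
\|(u_k)_{y,R}-p_k\|_{C^1(B_1)}\le C\gamma\qquad\text{for }y\in S_k,\ |\log R|\le20T .
\end{equation}

Let $\cM$ be the set of polynomials on $\R^n$ obtained by rigid motions from the forms $p(x')$ in a small closed neighborhood of $p_\infty$. The \emph{spine} of $P\in\cM$ is the $d$-plane $\{\nabla P=0\}$. The tangent space of $\cM$ at $p_\infty$ is the space $\cT$ of polynomials of degree at most two that vanish on $\{x'=0\}$. We write $\|w\|_{y,R}:=\|w_{y,R}\|_{W^{1,2}(B_1)}$.

\begin{lemma}[Reference Solutions, Proof in Appendix \ref{app:ref}]\label{lem:ref}
For large $k$ there are functions $U_P$, $P\in\cM$, constant in the directions of the spine of $P$, with the following properties. Here $\rho$ is the distance to that spine.
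\begin{enumerate}
\item[(a)] $2\Delta^2U_P=-\epsilon\vartheta(\rho)\delta(U_P)$, where $0\le\vartheta\le1$ and $\vartheta=1$ for $|\log\rho|\le20T$.
\item[(b)] $\|(U_P-P)_{y,R}\|_{C^{2,1/2}(\{1\le\rho\le2\})}\le C\gamma$ for all $R>0$ and all $y$ on the spine.
\item[(c)] $\|(U_P-P)-(U_{P'}-P')\|_{y,R}\le C\gamma\|P-P'\|_{y,R}$ if the spine of $P$ meets $B_R(y)$.
\end{enumerate}
\end{lemma}

\subsection{The Relative Energy}
Let $U=(U_P)_{y,R}$, where $y$ lies on the spine, $|\log R|\le15T$ and $|D^2P-D^2p_k|\le C\gamma$. Choose coordinates in which the spine is $\{x'=0\}$, and write $2\Delta^2U=-\epsilon\mu_U$. Let $\cC_R:=\{\rho<R,\ |z|<R\}$. In the rest of this section
\[
t:=\log(e/\rho),\qquad\psi(t):=\gamma^{-1}\sin(\gamma\min\{t,T\}).
\]
Thus $\ddot\psi=-\gamma^2\psi\chi_{\{t<T\}}$. We decompose a function as $\phi=\bar\phi+\phi^\perp$, where $\bar\phi$ is the average over rotations of $x'$, and we write $\bar\phi=\psi f$. With $L:=\partial_\rho^2+\rho^{-1}\partial_\rho+\Delta_z$ define
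\[
\D(\phi):=|D^2\phi^\perp|^2+(L\bar\phi)^2+4\rho^{-2}\psi^2|\nabla f|^2 .
\]
Let $\phi\in W_0^{2,2}(\cC_1)$. Since $\Delta\bar\phi=L\bar\phi+2\rho^{-1}\partial_\rho\bar\phi$, integration by parts gives
\[
\int(\Delta\bar\phi)^2\dd x=\int\big[(L\bar\phi)^2+4\rho^{-2}|\nabla\bar\phi|^2\big]\dd x.
\]
Using also $(\partial_t\bar\phi)^2=\psi^2\dot f^2+\partial_t(\psi\dot\psi f^2)-\psi\ddot\psi f^2$, we obtain
\begin{equation}\label{eq:ground}
\int(\Delta\phi)^2\dd x=\int\D(\phi)\dd x+\epsilon c_*\int\!\!\int_1^T\bar\phi^2\dd t\dd z .
\end{equation}

For a function $\phi\in W^{2,2}_0(B^4_1)$ of $x'$ alone we set
\begin{align*}
\cB(\phi)&:=\int\big(\chi_{\{U+\phi>0\}}-\chi_{\{U>0\}}\big)\dd x'-\int\phi\dd\mu_U,\\
\cN(\phi)&:=\epsilon\cB(\phi)+\epsilon c_*\int_1^T\bar\phi^2\dd t,\qquad
\cP(\phi):=\epsilon c_*\int_1^T\big((|\bar\phi|-\rho^2)^+\big)^2\dd t,\\
\|\phi\|^2&:=\|D^2\phi^\perp\|_{L^2}^2+\gamma\|D^2\phi\|_{L^2}^2+\int_1^\infty\psi^2\dot f^2\dd t .
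\end{align*}
We call $a:=f(T)$ the \emph{charge} of $\phi$. Since $f(1)=0$ and $\psi\ge2t/\pi$ on $[1,T]$,
\begin{equation}\label{eq:charge}
|a|\le C\|\phi\|,\qquad|f(t)-a|\le Ct^{-1/2}\|\phi\|\quad(1\le t\le T).
\end{equation}
These bounds use only the last term of the norm. For $\phi\in W_0^{2,2}(\cC_1)$, \eqref{eq:ground} therefore gives $\int|D^2\phi|^2\le CT\int\D(\phi)$, and so
\begin{equation}\label{eq:slice}
\int\|\phi(\cdot,z)\|^2\dd z\le C\int\D(\phi)\dd x .
\end{equation}

\begin{lemma}[Expansion of the Measure Term, Proof in Appendix \ref{app:exp}]\label{lem:exp}
As $k\to\infty$ the following hold for $\phi,\varphi\in W_0^{2,2}(B_1^4)$.
\begin{enumerate}
\item[(a)] $|\cN(\phi)-\cP(\phi)|\le C(a^2+\sigma^2)+o(1)\|\phi\|^2$. For each $\theta>0$,
\[
a^2\le\theta\cP(\phi)+C_\theta\sigma^2+o(1)\|\phi\|^2 .
\]
\item[(b)] Along a subsequence there are constants $c_\pm$ such that $\sigma^{-2}\cN(\phi_k)\to4\pi F(\alpha)$ whenever $\|\phi_k\|=O(\sigma)$ and $a_k/\sigma\to\alpha$. Here $F(0):=0$ and
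\[
F(\alpha):=\pi\alpha^2\log|\alpha|+c_\pm\alpha^2\qquad\text{for }\pm\alpha>0 .
\]
\item[(c)] If $\varphi=0$ for $\rho\le\rho_1$, then $\epsilon|\cB(\phi+\varphi)-\cB(\phi)|\le C(\rho_1)\gamma(\|\phi\|^2+\|\varphi\|^2)$.
\end{enumerate}
\end{lemma}

As $k\to\infty$ we have $\psi\to t$. Let $\D_\infty$ denote $\D$ with $t$ in place of $\psi$, the derivatives being taken off the spine. If $\D_\infty(\phi)$ is integrable and $\bar\phi=tf$, then the charge $a:=\lim_{t\to\infty}f(t,\cdot)$ exists in $L^2$.

\begin{remark}[Zero Charge]\label{rem:zero}
If in addition $\phi\in W^{1,2}$ has compact support in $\cC_1$ and $a=0$, then $\phi\in W^{2,2}$. Indeed, Hardy's inequality $\int f^2\dd t\le4\int t^2\dot f^2\dd t$ gives $\rho^{-1}\partial_\rho\bar\phi\in L^2$. So $\Delta\phi\in L^2$ off the spine, and the spine has zero $W^{1,2}$-capacity. We also recall that smooth functions vanishing near the spine are dense in $W^{2,2}_0(\cC_1)$, by the logarithmic cutoff.
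\end{remark}

We regard functions of $(\rho,z)$ also as functions on $\R^2\times\R^d$, with measure $\mathrm d\hat x=2\pi\rho\dd\rho\dd z$. There $L$ is the Laplacian. For $\phi=tf$ with charge $a$ put
\[
I(\phi):=\int t^2|\nabla f|^2\dd\hat x+\int F(a)\dd z .
\]
Differences of $I$ are computed on the support of the perturbation.

\begin{lemma}[Compactness]\label{lem:comp}
Let $y_k\in S_k$, $|\log R_k|\le12T$, $P_k\in\cM$ and $\sigma\le E_k\le C\gamma$. Suppose that $w_k:=(u_k-U_{P_k})_{y_k,R_k}/E_k$ satisfies $\|w_k\|_{W^{1,2}(B_2)}\le\Lambda$. Then a subsequence converges in $W^{1,2}_{loc}(\cC_1)$ to a function $w$ that is biharmonic off $\{x'=0\}$, and $\int_{\cC_R}\D_\infty(w)\le C_R(1+\Lambda^2)$ for $R<1$.
\begin{enumerate}
\item[(a)] If $E_k/\sigma\to\infty$, then $w$ is biharmonic in $\cC_1$.
\item[(b)] If $E_k=\sigma$, then $F(a)\in L^1_{loc}$ for the charge $a$ of $w$. Moreover,
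\begin{equation}\label{eq:limmin}
0\le\int\big[(L\varphi)^2+2L\bar w\,L\varphi\big]\dd x+4\pi\big[I(\bar w+\varphi)-I(\bar w)\big]
\end{equation}
for every $\varphi(\rho,z)$ with compact support in $\cC_1$ such that $\int\D_\infty(\varphi)$ and $I(\varphi)$ are finite.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:close}, $\|P_k-p_k(\cdot-y_k)\|_{y_k,R_k}\le C\gamma$. After rigid motions that tend to the identity, we are in the setting above. Put $v_k:=E_kw_k$. By \eqref{eq:ground},
\[
J(\phi):=\int(\Delta\phi)^2\dd x+\epsilon\int\cB(\phi(\cdot,z))\dd z=\int\D(\phi)\dd x+\int\cN(\phi(\cdot,z))\dd z .
\]
All cutoff functions below are smooth and depend on $(\rho,z)$. By the equation for $U$, minimality of $u_k$ means that $J(\eta v_k)\le J(\eta v_k+\varphi)$ whenever $\eta=1$ near $\supp\varphi$.

\emph{Step 1: energy bound.} Let $Y(\phi):=\int\D(\phi)\dd x+\int\cP(\phi)\dd z$. By Lemma \ref{lem:exp}(a) and \eqref{eq:slice}, $|J-Y|\le\frac12Y+C\sigma^2$. The functional $Y$ is the integral of a nonnegative density. Let $Y_R$ be the integral of this density for $v_k$ over $\cC_R$. Given $R<R'<1$, choose $\eta_1=1$ on $\cC_R$, and $\eta_2=1$ near $\supp\eta_1$ with support in $\cC_{R'}$. From $J(\eta_2v_k)\le J((\eta_2-\eta_1)v_k)$ we get
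\[
Y_R\le C(Y_{R'}-Y_R)+C(R'-R)^{-4}\|v_k\|^2_{W^{1,2}(B_2)}+C\sigma^2 .
\]
Here we used Hardy's inequality for $\int\rho^{-2}v_k^2$, and the fact that the density of $\cP$ increases with $|\bar\phi|$. Filling the hole and iterating \cite[Lemma 6.1]{G2} gives $Y_R\le C_R(1+\Lambda^2)E_k^2$.

\emph{Step 2: convergence.} Fix a cutoff $\eta$. By Step 1, $\eta w_k^\perp$ is bounded in $W^{2,2}$, and so is $\eta\bar w_k$ away from the spine. By \eqref{eq:charge}, $\int_{\{\rho<s\}}|\nabla(\eta\bar w_k)|^2\le Cs^2$. This gives strong subconvergence in $W^{1,2}$, and the energy bound passes to the limit. By \eqref{eq:charge} and \eqref{eq:slice}, the charges of $\eta w_k$ converge strongly in $L^2$. If $\varphi$ is smooth and supported off the spine, comparison with $v_k+E_k\varphi$ and Lemma \ref{lem:exp}(c) give $0\le2\int\Delta w\Delta\varphi+\int(\Delta\varphi)^2$. So $w$ is biharmonic off the spine.

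In case (a), the second estimate of Lemma \ref{lem:exp}(a) shows that $w$ has zero charge. By Remark \ref{rem:zero}, $w$ lies in $W^{2,2}_{loc}$ and is biharmonic across the spine.

\emph{Step 3: case (b).} Let $\phi_k:=\eta v_k(\cdot,z)$. The set of $z$ with $\|\phi_k\|>\Lambda'\sigma$ has measure $O(\Lambda'^{-2})$. On its complement, Lemma \ref{lem:exp}(b) applies uniformly. Together with Step 1 and Lemma \ref{lem:exp}(a), Fatou's lemma gives $F(a)\in L^1_{loc}$.

Now compare with $v_k+\sigma\psi\beta$, where $\beta(\rho,z)\in C_0^\infty(\cC_1)$. Since $\int\ddot\psi^2\dd t\le\gamma^2T\to0$, we have $L(\psi\beta)\to L(t\beta)$ in $L^2$. So the difference of the $\D$-terms converges, by weak convergence. By \eqref{eq:charge}, $|\bar\phi_k|+\sigma\psi|\beta|\le C(\|\phi_k\|+\sigma)/\gamma$ on $[1,T]$. This bound exceeds $\rho^2$ only if $T-t\le C\log(2+\|\phi_k\|/\sigma)$. Hence
\[
|\cP(\phi_k+\sigma\psi\beta)-\cP(\phi_k)|\le C\sigma(\|\phi_k\|+\sigma)\log(2+\|\phi_k\|/\sigma).
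\]
By Lemma \ref{lem:exp}(a) and the strong convergence of the charges, $\sigma^{-2}[\cN(\phi_k+\sigma\psi\beta)-\cN(\phi_k)]$ is thus uniformly integrable in $z$. Lemma \ref{lem:exp}(b) now proves \eqref{eq:limmin} for $\varphi=t\beta$.

For general $\varphi$, first mollify in $z$. This converges in energy, and the charge converges in $L^2\log L$. Then subtract some $t\beta$ with the same charge and approximate the remainder using Remark \ref{rem:zero}.
\end{proof}

\subsection{Doubling of the Excess}
For $y\in S_k$ and $|\log R|\le12T$ define
\[
E(y,R):=\sigma+\min_{P\in\cM}\|u_k-U_P\|_{y,R},\qquad\omega(\Lambda):=\max\{\Lambda,\Lambda^{-1}\}^{1/2}.
\]
By \eqref{eq:close}, $E\le C\gamma$. Suppose that $y_k\in S_k$, $|\log R_k|\le11T$ and
\begin{equation}\label{eq:doub}
\limsup_{k\to\infty}\frac{E(y_k,\Lambda R_k)}{E(y_k,R_k)}\le C\omega(\Lambda)\qquad\text{for all }\Lambda>0 .
\end{equation}
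Let $P_k$ be optimal for $E_k:=E(y_k,R_k)$, and define $w_k$ as in Lemma \ref{lem:comp}. By Lemma \ref{lem:ref}(c), the optimal polynomials at the radii $2^jR_k$ and $2^{j+1}R_k$ differ by at most $C2^{j/2}E_k$ in the norm of that scale. Sum these differences and apply Lemma \ref{lem:comp} at each scale. Along a subsequence, $w_k\to w$ in $W^{1,2}_{loc}(\R^n)$, and
\begin{equation}\label{eq:growth}
\|w\|_{0,\Lambda}\le C\Lambda^{1/2}\qquad(\Lambda\ge1).
\end{equation}
We may assume that $R_k^{-1}(S_k-y_k)\to S$. By \eqref{eq:close}, $S\subset\{x'=0\}$. If $y_k'\in S_k$ and $(y_k'-y_k)/R_k\to z_0$, then Lemma \ref{lem:ref}(c) and $E_k\to0$ give, locally uniformly in $\Lambda$,
\begin{equation}\label{eq:dist}
\frac{E(y_k',\Lambda R_k)-\sigma}{E_k}\to\min_{P\in\cT}\|w-P\|_{z_0,\Lambda}.
\end{equation}

Assume in addition that $E_k/\sigma\to\infty$. Then $w$ is biharmonic in $\R^n$, and by \eqref{eq:growth} it is a polynomial of degree at most two. Modulo $\cT$ it equals $q(z):=w(0,z)$. Letting $\Lambda\to0$ in \eqref{eq:doub} and \eqref{eq:dist} shows that $q$ has no constant or linear part. Hence in this case
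\begin{equation}\label{eq:lin}
q\text{ is a nonzero quadratic form and }\ E(y_k,\Lambda R_k)/E_k\to1\ \text{ for all }\Lambda>0.
\end{equation}

\begin{lemma}[Doubling]\label{lem:doub}
There is $C$ such that, for large $k$,
\[
E(y,\Lambda R)\le C\omega(\Lambda)E(y,R)\qquad\text{for }y\in S_k,\ |\log R|\le T,\ |\log\Lambda|\le10T .
\]
Moreover, if $|\log R_k|\le T$ and $E(y_k,R_k)/\sigma\to\infty$, then $\dim S\le n-5$.
\end{lemma}
\begin{proof}
Suppose the first claim fails at $(y_k,R_k)$ with constants tending to infinity. Let $\Lambda_k$ maximize $E(y_k,\Lambda R_k)/\omega(\Lambda)$ over $|\log\Lambda|\le10T$, and put $R_k':=\Lambda_kR_k$. Since $\sigma\le E\le1$, we have $|\log\Lambda_k|\le5T$. Also $E(y_k,R_k')/E(y_k,R_k)\to\infty$, and in particular $E(y_k,R_k')/\sigma\to\infty$. By maximality,
\[
\frac{E(y_k,\Lambda R_k')}{E(y_k,R_k')}\le\frac{\omega(\Lambda\Lambda_k)}{\omega(\Lambda_k)}\le\omega(\Lambda).
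\]
By \eqref{eq:lin} the left side tends to one, locally uniformly in $\Lambda$. If $|\log\Lambda_k|\to\infty$, the middle term equals $2^{-1/2}$ for $\Lambda=2$ or for $\Lambda=\frac12$. If $\log\Lambda_k$ is bounded, the left side tends to zero for $\Lambda=1/\Lambda_k$. Both cases are contradictory.

For the second claim let $z_0\in S$ and $y_k'$ be as in \eqref{eq:dist}. Inclusion of balls and the first claim give $E(y_k',R_k)\le C(z_0)E_k$. The first claim at $y_k'$ then yields $\min_{\cT}\|w-P\|_{z_0,\Lambda}\le C(z_0)\Lambda^{-1/2}$ for $\Lambda\le1$. This forces $q(z_0)=0$. So $S$ lies in the zero set of a nonzero polynomial on $\R^{n-4}$.
\end{proof}

\subsection{A Monotonicity Formula}
It remains to study sequences with $\log R_k=o(T)$ along which $E(y_k,R_k)/\sigma$ is bounded. We normalize these by $\sigma$ instead of $E_k$, and call the resulting pairs $(w,S)$ \emph{critical limits}.

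\begin{lemma}[Homogeneity of Blow-ups]\label{lem:weiss}
Let $(w,S)$ be a critical limit. There is a constant $c$ such that $\phi:=\bar w-c\rho^2$ satisfies $L\phi=0$ for $\rho>0$, and $\phi\not\equiv0$. If $z_0\in S$, $r_j\to0$ and $\phi_{z_0,r_j}$ converges in $W^{1,2}_{loc}(\R^n)$, then the limit is $2$-homogeneous.
\end{lemma}
\begin{proof}
\emph{Step 1.} On functions of $(\rho,z)$ one has $\Delta^2=(L+4\rho^{-1}\partial_\rho)L$. So $L\bar w$ is harmonic off the spine as a function on $\R^6\times\R^d$. Lemma \ref{lem:comp} at each scale and \eqref{eq:growth} give $\Lambda^{-n}\int_{\cC_\Lambda}(L\bar w)^2\dd x\le C\Lambda$ for $\Lambda\ge1$. Hence the singularity is removable, and $L\bar w$ is a constant $4c$ by Liouville's theorem. By Lemma \ref{lem:ref}(c), adding $c\sigma\rho^2$ to $P_k$ replaces $w$ by $w-c\rho^2$. Thus \eqref{eq:limmin} becomes
\begin{equation}\label{eq:almost}
I(\phi)\le I(\phi+\varphi)+\frac1{4\pi}\int(L\varphi)^2\dd x .
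\end{equation}
If $\phi\equiv0$, this fails for $\varphi=s\,t\beta$ with $\beta(0,\cdot)\not\equiv0$ and small $s$, because $F(\alpha)/\alpha^2\to-\infty$ as $\alpha\to0$. Lemma \ref{lem:comp} applies around every point of $S$, so we may assume $z_0=0$ in what follows.

\emph{Step 2: inner variation.} Write $\phi=tf$, $X:=x\cdot\nabla$ and $Z:=X-2$. Let $\eta(|x|)\in C_0^\infty(B_1)$ be constant near $0$, and put
\[
\phi^s(x):=e^{-2s\eta}\phi(e^{s\eta}x).
\]
Since $|x|^2L=X^2+d\,X+\Delta_{S^{d+1}}$, the function $L\phi^s$ vanishes where $\eta$ is locally constant. Elsewhere it is bounded by $C|s|(|\phi|+|X\phi|+|X^2\phi|)$, evaluated at $e^{s\eta}x$. Now $X\phi=tXf-f$ lies in $L^2_{loc}(\mathrm d\hat x)$ and is $L$-harmonic for $\rho>0$. Interior estimates give $\rho\nabla X\phi\in L^2_{loc}(\mathrm d\hat x)$. As $\mathrm dx=\pi\rho^2\dd\hat x$, we get $\int(L\phi^s)^2\dd x=O(s^2)$. By \eqref{eq:almost}, $I(\phi^s)\ge I(\phi)-Cs^2$.

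We have $\phi^s/t=e^{-2s\eta}(1-s\eta/t)f(e^{s\eta}x)$. After a change of variables, $I(\phi^s)$ is differentiable in $s$, so its derivative at $0$ vanishes. To compute it we use $Xt=-1$, the identity
\[
\int\eta\,\nabla(f^2)\cdot\nabla t\dd\hat x=2\pi\int\eta a^2\dd z-\int f^2\,\nabla\eta\cdot\nabla t\dd\hat x,
\]
and
\begin{equation}\label{eq:Fscale}
F(e^{-2h}a)=e^{-4h}\big(F(a)-2\pi ha^2\big).
\end{equation}
With $\tilde\eta:=(d+4)\eta+X\eta$, the two summands of $I(\phi^s)$ have the derivatives
\begin{gather*}
\int\big[-\tilde\eta\,t^2|\nabla f|^2+2Z\phi\;t\nabla f\cdot\nabla\eta-f^2\,\nabla\eta\cdot\nabla t\big]\dd\hat x+2\pi\int\eta a^2\dd z,\\
-\int\tilde\eta\,F(a)\dd z-2\pi\int\eta a^2\dd z .
\end{gather*}
The terms with $a^2$ cancel. Balls and spheres are now taken in $\R^{d+2}$, and $I_r$ denotes $I(\phi)$ computed on $B_r$. Let $\eta\to\chi_{B_r}$ and use $tXf=Z\phi+2\phi+f$. For almost every $r$,
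\[
r\,\partial_rI_r-(d+4)I_r=\frac1r\int_{\partial B_r}\big[2(Z\phi)^2+4\phi Z\phi+2fZ\phi+f^2\big].
\]
The last three terms add up to $(X-4)\big((2+1/t)\phi^2\big)$. Therefore
\begin{equation}\label{eq:W}
\begin{gathered}
W(\phi,r):=r^{-d-4}I_r-r^{-d-5}\int_{\partial B_r}\Big(2+\frac1t\Big)\phi^2\\
\text{satisfies}\qquad\partial_rW=2r^{-d-6}\int_{\partial B_r}(Z\phi)^2 .
\end{gathered}
\end{equation}

\emph{Step 3: scaling.} From $t^2|\nabla f|^2=|\nabla\phi|^2-\dv(\phi^2\nabla t/t)$ we get
\[
\int_{B_r}t^2|\nabla f|^2-\frac1r\int_{\partial B_r}\frac{\phi^2}t=\lim_{s\to0}\Big[\int_{B_r\cap\{\rho>s\}}|\nabla\phi|^2-2\pi\int_{|z|^2<r^2-s^2}\frac{\phi^2}t\Big|_{\rho=s}\dd z\Big].
\]
Rescaling by $R=e^{-h}$ replaces $t$ by $t-h$ in the last term, and $\phi^2/(t-h)-\phi^2/t\to ha^2$. By \eqref{eq:Fscale}, the change in the $F$-term compensates for this. Hence $W(\phi,Rr)=W(\phi_{0,R},r)$. Since $F$ is bounded below,
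\[
\int_{1/2}^1W(\phi,r_jr)\dd r\ge-C-C\int_{B_1}\phi_{0,r_j}^2\dd\hat x .
\]
The right side is bounded, by Hardy's inequality in $\R^n$. So $W(\phi,0+)$ is finite, and \eqref{eq:W} shows that $Z$ annihilates the limit of $\phi_{0,r_j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:four}]
Suppose that the limit of $S_k$ has positive $\Ha^s$-measure for some $s>d-1$. By Lemma \ref{lem:doub} with $y_k=0$ and $R_k=1$, there is a critical limit $(w,S)$ with $\Ha^s(S)>0$.

Given any such pair, choose $z_0\in S$ and $r_j\to0$ by Lemma \ref{lem:dens}, and choose $y_k'$ as in \eqref{eq:dist}. Consider the balls $B_{r_jR_k}(y_k')$ with $k=k(j)$ growing sufficiently fast. The limit set $S'$ of this diagonal sequence contains the blow-up of $S$, so $\Ha^s(S')>0$. By Lemma \ref{lem:doub} we obtain another critical limit $(w',S')$. By Lemma \ref{lem:ref}(c), $w_{z_0,r_j}\to w'$ modulo elements of $\cT$. Their averages are multiples of $\rho^2$, so applying $L$ shows that $\phi_{z_0,r_j}\to\phi'$. By Lemma \ref{lem:weiss}, $\phi'$ is $2$-homogeneous.

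The function $\phi'$ keeps the translation invariances of $\phi$. If $\phi$ is already homogeneous, then $\phi'$ is also invariant in the direction $z_0$. As $s>d-1$, we can choose $z_0$ outside any given proper subspace of $\R^d$. After at most $d+1$ steps we reach a critical limit whose function $\phi$ is $2$-homogeneous and independent of $z$. Since $L\phi=0$, this means $\phi\equiv0$, contradicting Lemma \ref{lem:weiss}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:dich}, each singular point has finite Laplacian, is of rank two, or is indefinite. The first set has dimension at most $n-5$ by Lemma \ref{lem:fin}, the second by Lemmas \ref{lem:bdd} and \ref{lem:unb}, and the third by Proposition \ref{prop:four} and Lemma \ref{lem:dens}. Equality is attained in Example \ref{ex:sharp}.
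\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v:=\Delta u$ and let $\mathcal G$ be the Dirichlet Green operator of $-\Delta$ in $\Omega$. Comparing $u$ with $u+s\phi$ for $0\le\phi\in W^{2,2}\cap W_0^{1,2}(\Omega)$ gives
\begin{equation}\label{eq:nav}
0\le-\int v\,\Delta\phi\le\|\Delta\phi\|_{L^2}\,|\{\phi\ne0\}|^{1/2}.
\end{equation}
As in \cite{M1}, the choice $\phi=\mathcal Gf$ with $f\ge0$ shows $v\ge0$. If $v\equiv0$, then $u$ is harmonic and positive, and there is nothing to prove. Otherwise Theorem \ref{thm:local} applies. If $n\le4$, we first add variables by Lemma \ref{lem:mu} to reach dimension five. A singular point would then produce a singular line, which is impossible. This proves (1). Part (3) follows from Lemma \ref{lem:quad} and \eqref{eq:slow}, and the regularity claims in (2) follow from Lemma \ref{lem:reg}.

Next we show that $u\in C(\overline\Omega)$. For $n\le3$ this is Sobolev's embedding. For $n\ge4$, let $b\in C^2(\overline\Omega)$ be comparable to the distance to $\partial\Omega$. The Green function is at most $C|x-y|^{2-n}\min\{1,b(y)/|x-y|\}$, see \cite{Wi}. Given $x\in\Omega$ and small $r$, put $s_j:=2^jr$ and let $\eta_j$ be a cutoff between $B_{2s_j}(x)$ and $B_{4s_j}(x)$. Set $\phi_j:=s_j^2\eta_j$ if $B_{4s_j}(x)\subset\Omega$, and $\phi_j:=s_jb\,\eta_j$ otherwise. Then $|\Delta\phi_j|\le C$ and
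\[
\mathcal G\chi_{B_r(x)}\le C\sum_{j\ge0,\ s_j\le\operatorname{diam}\Omega}2^{-jn}\phi_j .
\]
By \eqref{eq:nav}, $\int_{B_r(x)\cap\Omega}v\le Cr^n\log(1/r)$. Hence $\mathcal Gv$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. Since $u+\mathcal Gv$ is the harmonic extension of $u_0$, the function $u$ is continuous on $\overline\Omega$ and positive near $\partial\Omega$.

Thus $\{u=0\}$ is compact and $\mu$ is finite. By (1) and the growth bound in Lemma \ref{lem:mu}, $\mu(\Sigma)=\Ha^{n-1}(\Sigma)=0$. So $\mu=\delta(u)$ in all of $\Omega$, and
\[
\Ha^{n-1}(\{u=0\})=\int|\nabla u|\dd\mu<\infty .
\]
This completes (2) and gives \eqref{eq:EL} for compactly supported $\phi$. If $\phi$ is supported near $\partial\Omega$, then $u+s\phi$ has the same positivity set as $u$ for small $s$, so both sides of \eqref{eq:EL} vanish. A partition of unity proves (4).
\end{proof}

\section{Optimality Discussion and Closing Remarks}\label{sec:opt}
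\begin{example}[A Singular Set of Dimension $n-5$]\label{ex:sharp}
Let $x=(y,z)\in\R^5\times\R^{n-5}$ and $u(x):=|y|^2$. For compactly supported $\phi\in W^{2,2}$ we have $\int\Delta u\Delta\phi=0$. Rellich's inequality in $\R^5$ gives
\[
|\{u+\phi\le0\}|\le\int\frac{\phi^2}{|y|^4}\le\frac{16}{25}\int(\Delta_y\phi)^2\le\int(\Delta\phi)^2 .
\]
So $u$ is a local minimizer in $\R^n$ with $\Delta u=10$ and $\Sigma=\{0\}\times\R^{n-5}$. For the penalization $|\{u\ne0\}|$, minimizers with constant Laplacian were found in \cite{GM2}.
\end{example}

\begin{remark}[The Sign of the Laplacian]
Some sign condition is needed in Theorem \ref{thm:local}, since every nonpositive biharmonic function, such as $0$ or $-x_1^2$, is a local minimizer. For an arbitrary local minimizer, $\Delta u$ is superharmonic, and the theorem applies in each component of the open set $\{\Delta u>0\}$.
\end{remark}

\begin{remark}[Open Questions]
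Example \ref{ex:sharp} minimizes $\E$ on every bounded domain for its own clamped boundary data. We have not constructed positive Navier data for which the bound $n-5$ is attained. We also leave open whether $\Sigma$ is rectifiable, and whether it is locally finite for $n=5$.
\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:ref}}\label{app:ref}
We work in $\R^4$, where $G_4:=-\frac1{8\pi^2}\log|x|$ is the fundamental solution of $\Delta^2$. Let $\vartheta_j=\vartheta_0(\log\rho-j)$ be a smooth partition of unity, and put $\vartheta:=\sum_{|j|\le21T}\vartheta_j$. Define
\begin{gather*}
[V]_s:=\sup_{R>0}\|V_{0,R}\|_{C^s(\{1\le\rho\le2\})},\\
\mathcal F(U)(x):=-\frac\epsilon2\int\big(G_4(x-y)-G_4(y)+x\cdot\nabla G_4(y)\big)\vartheta\dd\delta(U)(y),
\end{gather*}
where $C^{5/2}$ means $C^{2,1/2}$. Let $p$ be close to a rotation of $p_\infty$. For $U,U'$ in a small $[\cdot]_{5/2}$-ball around $p$ we claim
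\begin{equation}\label{eq:contr}
[\mathcal F(U)]_{5/2}\le C\gamma,\qquad[\mathcal F(U)-\mathcal F(U')]_1\le C\gamma[U-U']_1 .
\end{equation}
The norms are scale invariant and $\epsilon T\le C\gamma$. So it suffices to prove these bounds with a constant in place of $C\gamma$ when $\epsilon\vartheta$ is replaced by $\vartheta_0$.

For $|y|\approx1$, the kernel and its $y$-gradient are $O(|x|^2)$ as $x\to0$ and $O(|x|)$ as $x\to\infty$, with the corresponding bounds for $x$-derivatives. The measure $\vartheta_0\delta(U)$ gives mass at most $Cs^3$ to balls of radius $s$. Since $|D^iG_4|\le C|x|^{-i}$ for $i\ge1$, the Hessian of its potential is locally $C^{0,1/2}$. This gives the first bound. For the second, put $U_s:=U'+s(U-U')$ and use
\[
\delta(U)-\delta(U')=\int_0^1(U-U')\,\delta'(U_s)\dd s,\qquad X=\frac{\nabla U_s}{|\nabla U_s|^2}.
\]
At most two derivatives fall on $G_4$, and $|x-y|^{-2}$ is integrable on three-dimensional surfaces, uniformly in $x$. This proves \eqref{eq:contr}.

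A closed $[\cdot]_{5/2}$-ball is complete for $[\cdot]_1$. So $U=p+\mathcal F(U)$ has a unique solution $U_p$ in it, and $[(U_p-p)-(U_{p'}-p')]_1\le C\gamma[p-p']_1$. The construction commutes with rotations. Extending $U_p$ constantly in $z$ and applying rigid motions defines $U_P$, and (a) and (b) hold.

For (c) we may rescale to the unit ball. If $\|P-P'\|_{0,1}\ge c$, then (c) follows from (b). Otherwise $P'=P''\circ O$, where $P''$ has the same spine as $P$ and $O$ is a rigid motion, with $|O-\mathrm{id}|+\|P''-P\|_{0,1}\le C\|P'-P\|_{0,1}$. Now use the Lipschitz dependence on $p$ and the bound $|D^2(U_{P''}-P'')|\le C\gamma$. \qed

\section{Proof of Lemma \ref{lem:exp}}\label{app:exp}
Extend $\phi$ by zero. Let $\eta_j(t)=\eta_0(t-T-j)$, $j\in\mathbb Z$, be a smooth partition of unity with $\supp\eta_0\subset[-1,1]$. Only indices $j\ge-T$ matter. Put $\rho_j:=\rho_0e^{-j}$ and $b_j:=\bar\phi|_{\rho=\rho_j}$. Let $o_j$ and $o_j^\perp$ be the norms of $\phi(\rho_j\cdot)-b_j$ and of $\phi^\perp(\rho_j\cdot)$ in $W^{2,2}(\{e^{-2}<\rho<e^2\})$. The inequalities of Poincar\'e and Hardy give
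\begin{equation}\label{eq:B1}
\sum o_j^2\le C\gamma^{-1}\|\phi\|^2,\qquad\sum(o_j^\perp)^2\le C\|\phi\|^2,\qquad|b_{j+1}-b_j|\le Co_j .
\end{equation}
By \eqref{eq:charge}, on $[1,T]$ we have
\begin{equation}\label{eq:B2}
|\bar\phi-a\psi|\le C\gamma^{-1/2}\|\phi\|,\qquad|\bar\phi|\le b:=\gamma^{-1}|a|+C\gamma^{-1/2}\|\phi\| .
\end{equation}
Note that $\epsilon b^2\le Ca^2+C\gamma\|\phi\|^2$.

\emph{Step 1: one annulus.} Let $\cB_j$ be $\cB(\phi)$ with the weight $\eta_j$ in both integrals, and let $\cQ_j:=\frac12\langle\delta'(U),\eta_j\phi^2\rangle$. We claim that
\begin{align}
|\cB_j|&\le C\rho_j^2(|b_j|+o_j)&&\text{for all }j,\label{eq:B3}\\
|\cB_j|&\le C(b_j^2+o_j^2),\quad|\cB_j-\cQ_j|\le C\big(|b_j|^{5/2}/\rho_j+o_j^2\big)&&\text{for }j<0.\label{eq:B4}
\end{align}
For $j<0$ we have $\mu_U=\delta(U)$ on the support of $\eta_j$. Rescale to $\rho_j=1$ and use a partition of unity by boxes in which either $|U|\ge c$ or some directional derivative of $U$ is at least $c$. On each segment in this direction, let $\lambda$ be the $W^{2,2}$-norm of $\phi$, which controls its $C^{1,1/2}$-norm. The contribution of the segment to $\cB_j$ is $O(\lambda)$, and its contribution to $\cQ_j$ is $O(\lambda^2)$.

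If $\lambda$ is small, both contributions vanish in boxes of the first kind. In boxes of the second kind, take $U$ as the coordinate on the segment, with resulting weight $\tilde\eta\in C^{1,1/2}$. The zero of $U+\phi$ lies at $-\phi(0)+\phi(0)\phi'(0)+O(\lambda^{5/2})$. So the contribution to $\cB_j$ is $-\frac12(\tilde\eta\phi^2)'(0)+O(\lambda^{5/2})$, and the leading term is the contribution to $\cQ_j$. In all cases the difference is at most
\[
C\min\{\lambda^2,\lambda^{5/2}\}\le C\big(|b_j|^{5/2}+\|\phi-b_j\|_{W^{2,2}}^2\big),
\]
with the norm taken on the segment. Integrating over the segments proves \eqref{eq:B3} and \eqref{eq:B4}. Part (c) follows from \eqref{eq:B4}, since only boundedly many annuli are involved.

After rescaling, $\cQ_j$ is a bounded quadratic form on $W^{2,2}$. By Lemma \ref{lem:ref}(b), it differs by $O(\gamma)$ from the corresponding form for the polynomial. With \eqref{eq:cp} and $s_j:=(o_j^\perp+\gamma o_j)|b_j|+o_j^2$ we obtain
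\begin{equation}\label{eq:B5}
\cQ_j=-c_*\int\eta_j\bar\phi^2\dd t+d_jb_j^2+O(s_j),\qquad|d_j|\le C\gamma,
\end{equation}
where $d_j$ does not depend on $\phi$. By \eqref{eq:B1}, \eqref{eq:B2} and the Cauchy-Schwarz inequality, $\epsilon\sum_{j<0}s_j\le C\gamma^{1/2}\|\phi\|^2$.

\emph{Step 2: proof of (a).} For $j<0$ we claim that
\begin{multline*}
\Big|\cB_j+c_*\int\eta_j\Big[\bar\phi^2-\big((|\bar\phi|-\rho^2)^+\big)^2\Big]\dd t\Big|\\
\le C\Big(\min\big\{|b_j|^{5/2}/\rho_j,\ \rho_j^2|b_j|\big\}+s_j+\gamma b_j^2\Big).
\end{multline*}
If $|b_j|\le\rho_j^2$, this follows from \eqref{eq:B4}, \eqref{eq:B5} and $|\bar\phi-b_j|\le Co_j$. If $|b_j|>\rho_j^2$, both terms on the left are at most
\[
C\min\{\rho_j^2(|b_j|+o_j),\ b_j^2+o_j^2\}\le C(\rho_j^2|b_j|+o_j^2).
\]
Since $|b_j|\le b$ and the $\rho_j$ form a geometric sequence, the minima add up to at most $Cb^2$. So do the terms $\gamma b_j^2$. For $j\ge0$, \eqref{eq:B1} and \eqref{eq:B3} give
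\begin{equation}\label{eq:B6}
|\cB_j|\le C\rho_j^2\,b\sqrt{1+j}.
\end{equation}
Altogether $|\cN-\cP|\le C\epsilon(b^2+\rho_0^4)+C\gamma^{1/2}\|\phi\|^2$, which is the first estimate.

For fixed $m$ and $t\in[T-m,T]$, \eqref{eq:B2} gives
\[
a^2\le C\gamma^2\big((|\bar\phi|-\rho^2)^+\big)^2+Ce^{4m}\sigma^2+C\gamma\|\phi\|^2 .
\]
Averaging over this interval yields the second estimate with $\theta=C/m$.

\emph{Step 3: proof of (b).} Pass to a subsequence along which the bounded sums $\sum_{-T\le j<0}d_j\sin^2(\gamma(T+j))$ converge, with limit $d_*$. In the situation of (b) we have $b\le C\rho_0^2$ and $\sum o_j^2+\sum_{j<0}s_j=o(\rho_0^4)$. Also $\rho_0^{-2}b_j=\alpha\sin(\gamma(T+j))+o(1)$, uniformly for $j\le0$. For fixed $m$, \eqref{eq:B4} and \eqref{eq:B5} therefore give
\[
\rho_0^{-4}\sum_{j<-m}\Big(\cB_j+c_*\int\eta_j\bar\phi^2\dd t\Big)=d_*\alpha^2+O(e^{-m})+o(1).
\]
Furthermore, $\phi_{0,\rho_0}\to\alpha$ in $W^{2,2}_{loc}$ and $U_{0,\rho_0}\to p_\infty$ in $C^2_{loc}$ on $\R^4\setminus\{0\}$. So each $\rho_0^{-4}\cB_j$ with $j\ge-m$ converges, and \eqref{eq:B6} controls the tail of the sum.

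Let $c:=c(p_\infty)$ and $\widetilde H(s):=H(s)-H(0)-sH'(0)$, with $H$ defined by $p_\infty$. Then $\widetilde H(s)=-cs^2+O(s^3)$ near zero and $|\widetilde H(s)|\le C|s|$. Letting $k\to\infty$ and then $m\to\infty$,
\[
\sigma^{-2}\cN(\phi_k)\to\frac{8\pi^2}c\Big(d_*\alpha^2+\int_0^\infty\big[\rho^4\widetilde H(\alpha/\rho^2)+c\alpha^2\chi_{\{\rho>1\}}\big]\frac{\mathrm d\rho}\rho\Big).
\]
The substitution $\rho=|\alpha|^{1/2}\rho'$ shows that the integral equals $\frac c2\alpha^2\log|\alpha|$ plus a multiple of $\alpha^2$ whose coefficient depends only on the sign of $\alpha$. This proves (b). \qed

\end{document}
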